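\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Smale's centralizer problem in Denjoy--Carleman classes]
{Smale's Centralizer Problem for\\ Denjoy--Carleman Diffeomorphisms\\ of Beurling and Roumieu Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M=(M_k)$ be log-convex and of moderate growth with $M_k^{1/k}\to\infty$, and let $A$ be any compact connected real analytic manifold. If $M$ is quasianalytic, we prove that the diffeomorphisms which commute only with their own powers are dense in the Lie groups $\Diff^{(M)}(A)$ and $\Diff^{\{M\}}(A)$, and residual in each Banach step of the latter. This answers the twelfth problem of Smale in these classes, with no assumption on the dynamics. Real analytic volume preserving and symplectic diffeomorphisms admit such approximations within their groups. For non-quasianalytic $M$, such as the Gevrey sequences, every diffeomorphism of Roumieu type commuting with a generic $f$ is locally a power of $f$ on a dense open set.
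\end{abstract}

\maketitle

\section{Introduction}

A sequence $M=(M_k)$ of positive numbers defines two classes of smooth mappings by the bounds $\|f^{(k)}\|\le C\rho^k\,k!\,M_k$. These are required for all $\rho>0$ in the Beurling class $C^{(M)}$ and for some $\rho>0$ in the Roumieu class $C^{\{M\}}$. Kriegl, Michor, and Rainer \cite{KMR} built a calculus in infinite dimensions for these classes. As its main application they showed that the diffeomorphisms of such a class on a compact manifold form a regular Lie group, and that the image of the exponential mapping contains no neighborhood of the identity \cite[Theorem 9.8]{KMR}.

This raises the question what a typical element of such a group looks like. In a connected Lie group of finite positive dimension every element commutes with a one-parameter subgroup. Smale expected the opposite for diffeomorphisms. The twelfth problem of his list \cite{Smale} asks whether every diffeomorphism of a compact manifold can be approximated by one with \emph{trivial centralizer}, i.e., one that commutes only with its own powers.

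In class $C^1$, Palis \cite{Palis} showed that a generic diffeomorphism lies in no flow, and Bonatti, Crovisier, and Wilkinson solved Smale's problem \cite{BCW}, also for conservative mappings \cite{BCWc}. Their perturbations are specific to the $C^1$-topology. In higher regularity Kopell \cite{Kopell} settled the circle. The other published results known to us assume some hyperbolicity; see Palis and Yoccoz \cite{PY}, Fisher \cite{Fisher}, Burslem \cite{Burslem}, Rocha and Varandas \cite{RV}, and, for real analytic mappings, Rocha \cite{Rocha}.

In this paper we solve Smale's problem on \emph{all} compact connected real analytic manifolds, for \emph{all} quasianalytic classes of \cite[Section 9]{KMR} other than $C^\omega$. Trivial centralizers are dense, for both Beurling and Roumieu type (Theorem \ref{thm:dense}). In the Roumieu case they are generic, and a generic $f$ has a stronger property: a relation $gf^lg^{-1}=f^{l'}$ with $l\ne0$ forces $g$ to be a power of $f$ (Theorem \ref{thm:generic}). The volume preserving and symplectic cases are treated at the same time. These classes have no bump functions, and we use neither periodic orbits nor a closing lemma.

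For non-quasianalytic classes we obtain less. Following \cite{BCW}, the problem has a local part, that $g$ is locally a power of $f$ on a dense open set, and a global part, that the exponent is constant. We prove the local part in all Roumieu classes. It already excludes flows, roots, and symmetries of finite order (Corollary \ref{cor:abelian}). We do not prove the global part without quasianalyticity, and our method does not reach $C^\omega$ or $C^\infty$.

The proof takes place in the cotangent bundle. We first show that for generic $f$ there are covectors over every open set which grow by an arbitrarily large factor both in the future and in the past. Then we perturb $f$ by a real analytic wave packet oscillating along such a covector. If $g$ commutes with the perturbed mapping and moves the center of the packet off its orbit, then $g$ has to reproduce the packet at one end of the orbit segment. But there the frequency is too high for $g$.

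Several tools are borrowed. The oscillatory integrals are of FBI type and are estimated by almost analytic extension, as in \cite{Dynkin}, \cite[Section 8.4]{Hormander}, and \cite{FNRS}. The escape of covectors is the basic mechanism in the microlocal study of Anosov systems \cite{FRS}, \cite{BJ}. Our category argument is that of Fort \cite{Fort}; compact sets of commuting mappings are used in a similar way in \cite{BCW}.

Section \ref{sec:groups} introduces the groups and their Banach steps. Section \ref{sec:growth} is devoted to the growth of derivatives, and Section \ref{sec:packets} to wave packets. Generic elements are studied in Section \ref{sec:generic}, and the density theorem is proved in Section \ref{sec:dense}.

\subsection*{Notation}
As in \cite{KMR}, $C^{[M]}$ denotes either of the two classes, and $d^j_e$ is the $j$-th derivative in the direction $e$. The flow of a vector field $v$ is $\exp(tv)$. The cotangent lift of a diffeomorphism $f$ is written $F\xi=\xi\circ(Df)^{-1}$. Differentials of Lipschitz functions are understood almost everywhere.

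\section{Groups of Denjoy--Carleman diffeomorphisms}\label{sec:groups}

\subsection{Hypothesis}
Throughout, $M_0=1\le M_1$, the sequence $M$ is log-convex, $M_{j+k}\le\sigma^{j+k}M_jM_k$ for some $\sigma$ (moderate growth), and
\[
m_k:=M_k^{1/k}\to\infty .
\]
This is \cite[Hypothesis 9.1]{KMR} without the case $C^{\{M\}}=C^\omega$. We call $M$ \emph{quasianalytic} if a $C^{\{M\}}$-function on a connected open set is determined by its Taylor series at one point. The sequences $M_k=(\log(k+e))^{\delta k}$, $0<\delta\le1$, are quasianalytic. The Gevrey sequences $M_k=k!^{\delta}$, $\delta>0$, are not.

The sequence $m_k$ increases and $m_{2j}\le\sigma m_j$. Hence there is $b\ge1$ with
\begin{equation}\label{eq:m}
m_k\le(2k/j)^b\,m_j\qquad(1\le j\le k).
\end{equation}
In particular $m_k$ grows at most polynomially.

\subsection{The groups and their Banach steps}
Let $A$ be a compact connected real analytic manifold without boundary, of dimension $d\ge1$. By \cite{Grauert} we may assume $A\subseteq\R^N$. We use the induced metric and the real analytic retraction $\pi$ of a tubular neighborhood onto $A$. Fix finitely many real analytic parametrizations $\varphi_i$, defined near the closed ball of radius $2$ in $\R^d$, such that the images of the open unit ball cover $A$. For smooth $u:A\to\R^N$ put
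\[
\|u\|_\rho:=\sup\Big\{\frac{|d_e^j(u\circ\varphi_i)(x)|}{\rho^j\,j!\,M_j}: i,\ j\ge0,\ |x|\le2,\ |e|=1\Big\}.
\]
The projective limit of the resulting Banach spaces is $C^{(M)}(A,\R^N)$, and their inductive limit is $C^{\{M\}}(A,\R^N)$. The group $\Diff^{[M]}(A)$ carries the induced topology. Since $m_k\to\infty$, a real analytic $u$ has $\|u\|_\rho<\infty$ for all $\rho$. By the Arzel\`a--Ascoli theorem, a sequence which is bounded for $\|\ \|_\rho$ has a subsequence converging for $\|\ \|_{2\rho}$.

Let $G$ be one of the following groups:
\begin{itemize}
\item the group of all smooth diffeomorphisms of $A$;
\item the subgroup preserving a real analytic volume form $\mu$, where $d\ge2$;
\item the subgroup preserving a real analytic symplectic form $\omega$; then $\mu:=\omega^{d/2}$.
\end{itemize}
In the last two cases we call $G$ \emph{conservative}. Let $G^\omega$ be the group of real analytic elements of $G$, and $\mathfrak g$ the space of real analytic vector fields whose flows lie in $G$. We define
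\[
\mathcal G_\rho:=\text{the closure of }G^\omega\text{ in }\{f\in G:\|f\|_\rho<\infty\}.
\]
This is an open subset of a complete metric space, thus a Baire space. The group $\Diff^{\{M\}}(A)$ is a countable union of compact sets, so genericity has to be understood in the steps $\mathcal G_\rho$. For $f\in G^\omega$ and $v\in\mathfrak g$ the curve $t\mapsto f\circ\exp(tv)$ is continuous in $\mathcal G_\rho$ near $t=0$, by the Cauchy estimates.

\begin{lemma}\label{lem:approx}
Every $f\in\Diff^{[M]}(A)$ is the limit of a sequence of real analytic diffeomorphisms. If $G$ is the full group, then $\Diff^{\{M\}}(A)=\bigcup_\rho\mathcal G_\rho$.
\end{lemma}

\begin{proof}
Let $u=f\circ\pi$ on a closed tubular neighborhood $\Omega$ of radius $\delta$. Let $E_t$ be the Gaussian of integral $1$ proportional to $e^{-t|x|^2}$, and let $u_t(x)=\int_\Omega E_t(x-y)u(y)\,dy$. Then $u_t$ is entire and $u_t\to f$ uniformly on $A$. With the outer normal $\nu$,
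\[
d_e^ju_t(x)=\int_\Omega E_t(x-y)\,d_e^ju(y)\,dy-\sum_{i<j}\int_{\partial\Omega}d_e^iE_t(x-y)\,d_e^{j-1-i}u(y)\,\langle e,\nu\rangle .
\]
For $x\in A$ and $y\in\partial\Omega$ the Cauchy estimates give, uniformly in $t\ge1$ and for each $\rho>0$,
\[
|d_e^iE_t(x-y)|\le C\,i!\,(4/\delta)^i\le C_\rho\,\rho^i\,i!\,M_i .
\]
Since $M_iM_{j-1-i}\le M_j$, the derivatives of the $u_t$ satisfy uniform $C^{[M]}$-bounds at the points of $A$. By Fa\`a di Bruno's formula (see \cite[Lemma 2.5]{KMR}), the mappings $\pi\circ u_t|_A$ are bounded in $C^{[M]}(A,\R^N)$ for large $t$. So they converge to $f$, in the Roumieu case in one of the norms $\|\ \|_\rho$, and eventually they are diffeomorphisms.
\end{proof}

\section{Growth of derivatives}\label{sec:growth}

\begin{theorem}\label{thm:growth}
For $f$ in a residual subset of $\mathcal G_\rho$ and for every non-empty open $B\subseteq A$,
\[
\sup\{\|Df^n(x)^{-1}\|:x\in B,\ n\in\Z\}=\infty .
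\]
\end{theorem}

\begin{proof}
It suffices to consider countably many small balls $B$. The condition that the supremum is at most $C$ is closed. We assume that it holds on a non-empty open set $\mathcal U\subseteq\mathcal G_\rho$ and derive a contradiction. Put $U_f=\bigcup_{n\in\Z}f^n(B)$.

\smallskip\noindent{\bf Step 1: Uniform bounds.}
Let $f\in\mathcal U$, let $B'$ be a ball with closure in $B$, and let $r$ be its distance from $A\setminus B$. A path of length less than $r/C$ which starts in $f^n(B')$ cannot leave $f^n(B)$. So the orbit of $B'$ is relatively compact in $U_f$. Consequently, the orbit of each compact subset of $U_f$ is relatively compact in $U_f$.

Cover the orbit of $B'$ by the sets $f^j(B)$, $|j|\le j_0$. For $x\in B'$ and $n\in\Z$ there is such a $j$ with $y=f^{n-j}(x)\in B$, and $Df^{n-j}(x)=Df^{j-n}(y)^{-1}$. Thus $\|Df^n(x)\|$ is bounded for $x\in B'$ and $n\in\Z$. By Baire's theorem we may shrink $B$ and $\mathcal U$ and enlarge $C$ so that
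\begin{equation}\label{eq:bounded}
\|Df^n(x)\|\le C\qquad(f\in\mathcal U,\ x\in U_f,\ n\in\Z).
\end{equation}
From now on $f\in\mathcal U\cap G^\omega$. For $v\in\mathfrak g$ we put $f_t=f\circ\exp(tv)$. If $t$ is small, then $f_t\in\mathcal U$ and $U_{f_t}$ contains a given compact subset of $U_f$. Averaging the Riemannian volume on $U_{f_t}$ along $f_t$, we get an $f_t$-invariant measure $\mu_t$ on $U_{f_t}$ with density between $C^{-d}$ and $C^d$.

\smallskip\noindent{\bf Step 2: Eigenfunctions.}
An \emph{eigenfunction} is a complex Lipschitz function $z$ on $A$ with compact support in $U_f$ such that $z\circ f=e^{i\alpha}z$ for some real $\alpha$. We claim that, almost everywhere on $U_f$, the differentials of countably many eigenfunctions span the complexified cotangent space.

Let $\phi$ be smooth with support in a compact invariant set $S\subseteq U_f$. By \eqref{eq:bounded}, the functions $\phi\circ f^n$ are uniformly Lipschitz, and the closure of $\{f^n|_S\}$ is a compact abelian group of homeomorphisms. Averaging $\phi$ over this group against a character gives an eigenfunction. So averaging against an approximate identity of non-negative trigonometric polynomials gives finite sums of eigenfunctions. They converge uniformly to $\phi$ with bounded Lipschitz constants. Their differentials converge weakly in $L^2$ to $d\phi$, and suitable convex combinations converge almost everywhere. The claim follows.

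\smallskip\noindent{\bf Step 3: Every real invariant Lipschitz function $h$ with compact support in $U_f$ is constant.}

Let first $G$ be the full group, and suppose that $\nabla h\ne0$. Choose $v\in\mathfrak g$ with $\|v-\nabla h\|_{L^2}\le\frac12C^{-2d}\|\nabla h\|_{L^2}$. Then
\begin{equation}\label{eq:positive}
\int dh(v)\,d\mu_t\ge\tfrac12C^{-d}\|\nabla h\|_{L^2}^2
\end{equation}
for small $t$. But $(h\circ f_t-h)/t=(h\circ\exp(tv)-h)/t$ has $\mu_t$-integral zero and tends to $dh(v)$ in $L^1$. This is a contradiction.

Now let $G$ be conservative. In the symplectic case put $\Theta=\omega$ and $\gamma=1$. In the volume preserving case put $\Theta=\mu$, and let $\gamma$ be the real or imaginary part of
\[
\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_{d-2}}{z_{d-2}},
\]
where the $z_i$ are eigenfunctions without zeros on $\supp h$. Then $\gamma$ is invariant and weakly closed near $\supp h$.

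\smallskip\noindent{\bf Claim.} {\it We have $dh\wedge\gamma=0$.}

For a finite union $J\subseteq\R$ of bounded open intervals define the bounded invariant vector field $w_J$ by
\[
\iota_{w_J}\Theta=1_{\{h\notin J\}}\,dh\wedge\gamma=d(h_J\gamma),\qquad h_J=\int_0^h1_{\R\setminus J}.
\]
A weakly closed $L^2$-form is a limit of closed real analytic forms, by expansion in eigenforms of the Laplacian. So for each $\delta\in(0,1)$ there is $v\in\mathfrak g$ with $\|v-w_J\|\le\delta$. Here norms and inner products are those of $L^2(\mu)$.

Fix $s\in(0,1)$, let $n$ be large, and put $t=s/n$. For a function $\phi$ write $\phi_j=\phi\circ f^{-j}$ and $T_j\phi=\phi_j\circ f_t^j$. If the $\phi_j$ are uniformly Lipschitz, then
\[
T_{j+1}\phi-T_j\phi=\int_0^td\phi_j(v)\circ\exp(\tau v)\circ f_t^j\,d\tau .
\]
All these mappings preserve $\mu$. Therefore, for $j\le n$,
\begin{equation}\label{eq:T}
\|T_j\phi-\phi\|=O(s),\qquad\text{and}\qquad\|T_j\phi-\phi\|=O(s\delta)\ \text{ if }d\phi(w_J)=0 .
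\end{equation}
Fix smooth real $\phi,\phi'$ with compact support in $U_f$. By the invariance of $w_J$,
\[
\langle T_{j+1}\phi-T_j\phi,T_j\phi'\rangle=\langle\phi_j\circ\exp(tv)-\phi_j,\phi'_j\rangle=t\langle d\phi(w_J),\phi'\rangle+O(t\delta+t^2).
\]
Summing over $j<n$ and using \eqref{eq:T} for $\phi'$, we get
\begin{equation}\label{eq:drift}
\langle T_n\phi-\phi,\phi'\rangle=s\langle d\phi(w_J),\phi'\rangle+O(s\delta+s^2),
\end{equation}
with constants independent of $J$, $\delta$, $s$, and $n$.

The invariant function $\chi=\operatorname{dist}(h,\R\setminus J)$ satisfies $d\chi(w_J)=0$ and $d(\chi\phi)(w_J)=0$. By \eqref{eq:T},
\[
\chi\,(T_n\phi-\phi)=(\chi-T_n\chi)\,T_n\phi+T_n(\chi\phi)-\chi\phi
\]
tends to $0$ in $L^2$ as $\delta\to0$, with $n$ large depending on $v$. By \eqref{eq:bounded}, applied to $f$ and $f_t$, the Lipschitz constant of $T_n\phi$ is at most $C^2$ times that of $\phi$. So a subsequence of the $T_n\phi$ converges uniformly, and the limit equals $\phi$ on $h^{-1}(J)$.

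Let $D\subseteq A$ be finite and $\varepsilon$-dense, and take $J\supseteq h(D)$. Then the limit is $O(\varepsilon)$-close to $\phi$ on all of $A$, and \eqref{eq:drift} gives
\[
\langle d\phi(w_J),\phi'\rangle=O(s+\varepsilon/s).
\]
As $J$ shrinks to $h(D)$, the field $w_J$ tends to $w_\emptyset$ in $L^2$, because $dh=0$ almost everywhere on each level set of $h$. Now let $\varepsilon\to0$ and then $s\to0$. Since $\phi$ and $\phi'$ were arbitrary, $w_\emptyset=0$. This proves the claim.

\smallskip
In the symplectic case the claim says that $dh=0$. In the volume preserving case let $z_1,\dots,z_{d-2}$ be any eigenfunctions, and apply the claim to $\chi=(|z_1\cdots z_{d-2}|-\varepsilon)_+$ and to $\chi h$ in place of $h$. Letting $\varepsilon\to0$, we find that $dh\wedge dz_1\wedge\dots\wedge dz_{d-2}=0$ where no $z_i$ vanishes. The same holds almost everywhere on the zero set of $z_i$, since $dz_i=0$ there. By Step 2, $dh=0$.

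\smallskip\noindent{\bf Step 4: Conclusion.}
Apply Step 3 to $h=\sup_n\phi\circ f^n$, where $\phi\ge0$ is a non-zero smooth function with compact support in $B$. It follows that $U_f=A$. Thus, for every $f\in\mathcal U\cap G^\omega$, all invariant Lipschitz functions are constant. So we may normalize the non-zero eigenfunctions by $|z|=1$. Each gives a real, weakly closed, invariant form $\eta=dz/(iz)$.

There are such a $z$ and a field $v\in\mathfrak g$ for which $\int\eta(v)\,d\mu_t$ has a positive lower bound for small $t$. For the full group take a non-constant $z$ and argue as for \eqref{eq:positive}. In the conservative case we take $\mu_t=\mu$. By the mean ergodic theorem and the density of Lipschitz functions, all invariant $L^2$-functions are constant. By Step 2 there are $\eta_1,\dots,\eta_d$ which are independent on a set of positive measure. Define $w$ by $\iota_w\omega=\eta_1$ or by $\iota_w\mu=\eta_1\wedge\dots\wedge\eta_{d-1}$, respectively. Some $\eta_j(w)$ is a non-zero invariant function, hence a non-zero constant. Now approximate $\pm w$ in $L^2$ by $v\in\mathfrak g$.

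Normalize $\mu_t$ to mass $1$. Write $z\circ f=e^{i\alpha}z$ and $z\circ\exp(tv)=ze^{ia_t}$, where $a_t$ is real, continuous in $t$, and $a_0=0$. Then $a_t/t\to\eta(v)$ in $L^1$. So $\tau(t):=\int a_t\,d\mu_t$ is positive for small $t>0$. The sums $\Sigma_n=\sum_{j<n}a_t\circ f_t^j$ satisfy
\[
z\circ f_t^n=z\,e^{i(n\alpha+\Sigma_n)}.
\]
By \eqref{eq:bounded} they are Lipschitz uniformly in $n$ and $t$. Hence $\Sigma_n-n\tau(t)$ is uniformly bounded, and $\tau$ is continuous as a uniform limit of $\Sigma_n/n$. As $\tau(0)=0$, we can choose a small $t$ with $\alpha+\tau(t)\in2\pi(\mathbb Q\setminus\Z)$.

As in the Gottschalk--Hedlund theorem, the Lipschitz function $c=\limsup_n(\Sigma_n-n\tau(t))$ satisfies $c\circ f_t=c-a_t+\tau(t)$. So $z'=ze^{ic}$ satisfies $z'\circ f_t=e^{i(\alpha+\tau(t))}z'$. A power of $z'$ is $f_t$-invariant, thus constant. Since $A$ is connected, $z'$ is constant. This contradicts $e^{i(\alpha+\tau(t))}\ne1$.
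\end{proof}

\subsection{Escaping covectors}
For $R\ge1$ and positive integers $l,L$, let $O^l_{R,L}(f)$ be the set of $p\in A$ for which there are a unit covector $\xi$ at $p$ and $m,n\in\{1,\dots,L\}$ with
\[
|F^{ln}\xi|>R,\qquad|F^{-lm}\xi|>R,\qquad f^j(p)\ne p\quad(1\le j\le l\max\{m,n\}).
\]
This condition is open in $(f,p)$ for the $C^1$-topology.

\begin{corollary}\label{cor:escape}
Let $f$ be as in Theorem \ref{thm:growth}. Then the non-periodic points of $f$ are residual in $A$, and $\bigcup_LO^l_{R,L}(f)$ is dense for all $R$ and $l$.
\end{corollary}

\begin{proof}
No non-zero power of $f$ is the identity on an open set, since the derivatives of all iterates would be bounded on a ball in that set. This gives the first assertion.

The conclusion of Theorem \ref{thm:growth} also holds for $f^l$, so let $l=1$. Given a ball, there are $n\ne0$ and a non-empty open set $W$ of covectors over it with $|\xi|<1$ and $|F^n\xi|>R$ for $\xi\in W$. By symmetry let $n>0$. Suppose that $|F^{-m}\xi|\le R$ for all $\xi\in W$ and $m\ge1$. The lift $F$ preserves the Liouville volume, and $\{|\xi|\le R\}$ has finite volume. By Poincar\'e's recurrence argument there are $\xi\in W$ and $m>n$ with $F^{-m}\xi\in W$. Then $|F^{-(m-n)}\xi|>R$, a contradiction.

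So $|F^{-m}\xi|>R$ holds on a non-empty open subset of $W$ for some $m\ge1$. Choose $\xi$ in it over a non-periodic point, and normalize.
\end{proof}

\section{Wave packets}\label{sec:packets}

For a positive integer $\kappa$ let
\[
K_\kappa:=\{g\in\Diff^{\{M\}}(A):\|g\|_\kappa\le\kappa,\ \|Dg^{-1}\|\le\kappa\}.
\]
These sets increase, are compact in the $C^\infty$-topology, and exhaust $\Diff^{\{M\}}(A)$.

Let $c_0\ge1$ bound the derivatives of the $\varphi_i$ and of their inverses, on a small complex neighborhood of the ball of radius $2$. For a unit covector $\xi=\langle\zeta,\ \rangle$ at $p$, where $\zeta\in T_pA$, put
\[
\psi(x)=\langle\zeta,x-p\rangle+i\sum_{j=1}^N(x_j-p_j)^2 .
\]
Let $c_1$ bound $|d\psi|$, for all $p$ and $\xi$, on a large ball in $\mathbb C^N$ containing $A$. Given $\rho$ and $\kappa$ we define
\[
q=(16b)^{-b},\qquad\beta=\frac{q\rho}{16c_0c_1},\qquad\lambda_k=\beta\,k\,m_k,\qquad R(\rho,\kappa)=1+\frac{4c_0\kappa}{\beta}.
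\]
It is essential that $R(\rho,\kappa)$ does not depend on any diffeomorphism. The frequency $\lambda=\lambda_k$ grows at most polynomially in $k$, and $\lambda/k\to\infty$. So $e^{-c\lambda}=O(2^{-k})$ for each $c>0$.

\begin{lemma}\label{lem:decay}
Let $\Psi$ and $\phi$ be complex valued real analytic functions on $A\times A$ and on $A$, respectively. Assume that $\Im\phi>0$ on $A\setminus\{x_0\}$, that $\Im\phi(x_0)=0$, and that $|d\phi(x_0)|>R(\rho,\kappa)$. Then, uniformly for $g\in K_\kappa$,
\[
\int_A\Psi(x,g(x))\,e^{i\lambda_k\phi(x)}\,dx=O(2^{-k}).
\]
\end{lemma}

\begin{proof}
Put $R=R(\rho,\kappa)$. The covector $d\phi(x_0)$ is real. Work in a chart $\varphi_i$ with $x_0$ in the unit ball, and rotate it so that $\partial_1\phi(x_0)>R/c_0$. Absorb the volume density into $\Psi$, and extend $\Psi$ holomorphically, using $\pi$ in the second variable. On a small cube $Q$ centered at $x_0$ and for small $s\ge0$,
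\begin{equation}\label{eq:phase}
\Im\phi(x+ise_1)\ge\Im\phi(x)+\frac{sR}{2c_0}.
\end{equation}
The complement of $Q$ contributes $O(e^{-c\lambda})$. For $0\le s\le s_k:=1/(2\kappa m_k)$ put
\[
\tilde g(x,s)=\sum_{j<k}\frac{(is)^j}{j!}\,\partial_1^jg(x).
\]
The $j$-th term has norm at most $\kappa(m_j/2m_k)^j$. This is at most $\kappa2^{-j}$, and it tends to $0$ for fixed $j\ge1$ because $m_k\to\infty$. So $\tilde g-g\to0$ uniformly, and for large $k$ the function
\[
H(x,s)=\Psi\big(x+ise_1,\tilde g(x,s)\big)\,e^{i\lambda\phi(x+ise_1)}
\]
is defined. We have
\[
|(\partial_1+i\partial_s)\tilde g|=\frac{s^{k-1}}{(k-1)!}\,|\partial_1^kg|\le k\,s^{k-1}\kappa^{k+1}M_k,
\]
and the integral of the right-hand side over $[0,s_k]$ is $\kappa2^{-k}$.

Apply Green's formula to $H$ in the variables $(x_1,s)$. The area term is $O(2^{-k})$. By \eqref{eq:phase} the two vertical sides contribute $O(e^{-c\lambda})$, and on the side $s=s_k$ the exponential factor is at most $\exp(-\beta kR/(4c_0\kappa))\le e^{-k}$. The side $s=0$ gives the integral over $Q$.
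\end{proof}

\subsection{The perturbation}\label{ss:pert}
Let $\xi$ be a unit covector at $p$. We choose a complex real analytic vector field $V$ with $V(p)$ real and non-zero, as follows. For the full group any such field will do. In the symplectic case let $\iota_V\omega=d\psi$. In the volume preserving case let $\iota_V\mu=d\psi\wedge\gamma$, where $\gamma$ is the restriction of a real constant $(d-2)$-form on $\R^N$ with $\xi\wedge\gamma(p)\ne0$. In each case
\[
v_k:=(2/3)^k\,\Re\big(e^{i\lambda_k\psi}V\big)\in\mathfrak g .
\]
Put $\theta_k=\exp(v_k)$. Outside any neighborhood of $p$, the mappings $\theta_k^{\pm1}$ differ from the identity by $O(e^{-c\lambda})$.

\begin{lemma}\label{lem:small}
For every $f\in G^\omega$ we have $f\circ\theta_k\to f$ in $\mathcal G_\rho$.
\end{lemma}

\begin{proof}
Let $A_r$ be the $r$-neighborhood of $A$ in its complexification, and let $r_k=1/(16c_1\beta m_k)$. Then $r_k\to0$, at most polynomially fast. On $A_{2r_k}$ the field $v_k$ is holomorphic and of size
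\[
O\big((2/3)^ke^{2c_1r_k\lambda}\big)=O\big((2/3)^ke^{k/8}\big)=O(e^{-k/4}).
\]
So $f\circ\theta_k-f$ is holomorphic and $O(e^{-k/4})$ on $A_{r_k}$. The Cauchy estimates on discs of radius $r_k/c_0$ in the charts give
\[
\|f\circ\theta_k-f\|_\rho\le Ce^{-k/4}\,\sup_j\frac{(q\,m_k)^j}{M_j}.
\]
For $j=0$ and for $j\ge k$ the quotient is at most $1$. For $1\le j<k$ it is, by \eqref{eq:m}, at most $(k/(8bj))^{bj}\le e^{k/8}$.
\end{proof}

For integers $l\ge1$ and $l'$ we put
\[
Z^{l,l'}_\kappa(f):=\{g\in K_\kappa:g\circ f^l=f^{l'}\circ g\}.
\]
The relation $g\in Z_\kappa^{l,l'}(f)$ is closed in $(f,g)$.

\begin{proposition}\label{prop:key}
Let $f\in G^\omega$ and $p\in O^l_{R,L}(f)$, where $R=R(\rho,\kappa)$. Then there is a sequence $f_k\to f$ in $\mathcal G_\rho$ with the following property. If $g_k\in Z^{l,l'}_\kappa(f_k)$ and $g_k\to g$ along a subsequence, then $g(p)=f^i(p)$ for some $|i|\le|l'|L$.
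\end{proposition}

\begin{proof}
Take $\xi,m,n$ from the definition of $O^l_{R,L}(f)$, and put $f_k=f\circ\theta_k$ with $\theta_k$ as in Section \ref{ss:pert}. By Lemma \ref{lem:small}, $f_k\to f$. Suppose that
\begin{equation}\label{eq:avoid}
f^i(g(p))\ne p\qquad(|i|\le|l'|L).
\end{equation}
The relation between $f_k$ and $g_k$ implies
\begin{equation}\label{eq:relation}
f_k^{-l'n}\circ g_k\circ f_k^{ln}=g_k=f_k^{l'm}\circ g_k\circ f_k^{-lm}.
\end{equation}
Consider the corresponding expressions with $f$ in place of $f_k$:
\[
H_k^+=f^{-l'n}\circ g_k\circ f^{ln},\qquad H_k^-=f^{l'm}\circ g_k\circ f^{-lm}.
\]
Both converge to $g$ in $C^\infty$.

Let $W$ be a small ball around $p$, on whose closure $d\psi\ne0$, and evaluate both sides of \eqref{eq:relation} at $x\in W$. The first factor $\theta_k$ on the left acts at $x$. Every other factor $\theta_k^{\pm1}$ acts near a point $f^j(p)$ with $0<|j|\le l\max\{m,n\}$, or near a point $f^i(g(p))$ with $|i|\le|l'|L$. By the choice of $p$ and by \eqref{eq:avoid}, none of these points is $p$. Hence, if $W$ is small enough and $k$ is large,
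\[
H_k^+\circ\theta_k=H_k^-+O(e^{-c\lambda})\qquad\text{on }W .
\]
Moreover,
\[
H_k^+\circ\theta_k=H_k^++DH_k^+v_k+O\big(\lambda\,(4/9)^k\big),
\]
and $\lambda\,(4/9)^k=O(2^{-k})$.

Put $E=e^{i\lambda\psi}$, $\nu=Dg(p)V(p)\in\R^N\setminus\{0\}$, and $a_k=\langle DH_k^+V,\nu\rangle$, where the scalar product is extended bilinearly. Then $a_k$ converges in $C^1$, and $a_k(p)\to|\nu|^2$. We obtain
\begin{equation}\label{eq:main}
\langle H_k^--H_k^+,\nu\rangle=(2/3)^k\,\Re(Ea_k)+O(2^{-k})\qquad\text{on }W .
\end{equation}
We multiply \eqref{eq:main} by $E$ and integrate over $W$.

On the left we may integrate over $A$ instead, with an error $O(e^{-c\lambda})$. In the integral containing $H_k^+$ substitute $y=f^{ln}(x)$. It takes the form considered in Lemma \ref{lem:decay}, with $\phi=\psi\circ f^{-ln}$ and $x_0=f^{ln}(p)$, and $d\phi(x_0)=F^{ln}\xi$ has norm greater than $R$. For $H_k^-$ substitute $y=f^{-lm}(x)$; then $d\phi(x_0)=F^{-lm}\xi$. So the left-hand side contributes $O(2^{-k})$.

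On the right, $2E\,\Re(Ea_k)=|E|^2\bar a_k+E^2a_k$, where $|E|^2=e^{-2\lambda|x-p|^2}$. The first term has integral $(|\nu|^2+o(1))\int_W|E|^2$. Since $d\psi\ne0$, one integration by parts shows that the second has integral $O(\lambda^{-1})\int_W|E|^2+O(e^{-c\lambda})$. As $\int_W|E|^2\ge c\lambda^{-d/2}$, we arrive at
\[
(2/3)^k\,\lambda_k^{-d/2}=O(2^{-k}).
\]
This is impossible, because $\lambda_k$ grows at most polynomially.
\end{proof}

\section{Centralizers of generic elements}\label{sec:generic}

\begin{theorem}\label{thm:generic}
For each $\rho>0$ there is a residual set $\mathcal R_\rho\subseteq\mathcal G_\rho$ such that each $f\in\mathcal R_\rho$ satisfies the conclusion of Theorem \ref{thm:growth} and has the following properties.
\begin{enumerate}
\item If $g\in Z^{l,l'}_\kappa(f)$ and $p\in O^l_{R(\rho,\kappa),L}(f)$, then $g(p)=f^i(p)$ for some $|i|\le|l'|L$.
\item Let $g\in\Diff^{\{M\}}(A)$ satisfy $gf^lg^{-1}=f^{l'}$ with $l\ne0$. Then near each point of a dense open subset of $A$, $g$ coincides with a power of $f$.
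\item If $M$ is quasianalytic, then each $g$ as in \textup{(2)} is a power of $f$. In particular, the centralizer and the normalizer of $\langle f\rangle$ in $\Diff^{\{M\}}(A)$ are equal to $\langle f\rangle$.
\end{enumerate}
\end{theorem}

\begin{proof}
In each compact metrizable space $K_\kappa$ choose a countable family of closed sets $\mathcal F$ which contains a neighborhood basis of every point. For each of them and all $l,l'$, the set
\[
\{f\in\mathcal G_\rho:Z^{l,l'}_\kappa(f)\cap\mathcal F\ne\emptyset\}
\]
is closed, so its boundary is nowhere dense. We obtain $\mathcal R_\rho$ by removing these countably many boundaries from the residual set of Theorem \ref{thm:growth}.

(1) Suppose that the assertion fails for $f\in\mathcal R_\rho$, $g$, and $p$. Put $R=R(\rho,\kappa)$. There are a neighborhood $\mathcal F$ of $g$ from our family and an open neighborhood $\mathcal U$ of $f$ such that, for all $f'\in\mathcal U$ and $g'\in\mathcal F$,
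\[
p\in O^l_{R,L}(f')\qquad\text{and}\qquad g'(p)\ne f'^i(p)\quad(|i|\le|l'|L).
\]
By the definition of $\mathcal R_\rho$ we may shrink $\mathcal U$ so that $Z^{l,l'}_\kappa(f')$ meets $\mathcal F$ for all $f'\in\mathcal U$. Choose a real analytic $f'\in\mathcal U$, and let $f_k\to f'$ be given by Proposition \ref{prop:key}. For large $k$ there is $g_k\in Z^{l,l'}_\kappa(f_k)\cap\mathcal F$. A subsequence converges to some $g'\in\mathcal F$, which contradicts the proposition.

(2) We may assume $l\ge1$ and $g\in K_\kappa$. By Corollary \ref{cor:escape}, each non-empty open set contains a ball which lies in some $O^l_{R,L}(f)$. By (1), finitely many of the closed sets $\{g=f^i\}$ cover this ball. One of them has an interior point in it.

(3) By (2), $g$ agrees with some $f^i$ on a non-empty open set. Both are of class $C^{\{M\}}$, and $A$ is connected.
\end{proof}

\begin{corollary}\label{cor:abelian}
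Let $f\in\mathcal R_\rho$, where $M$ need not be quasianalytic. Then the centralizer of $f$ in $\Diff^{\{M\}}(A)$ is abelian and torsion free. It contains no non-trivial one-parameter subgroup and no $g$ with $g^j=f$, $j\ge2$. It is trivial if $f$ has a dense orbit.
\end{corollary}

\begin{proof}
For $g$ in the centralizer let $O_g$ be the dense open set of points near which $g$ is a power of $f$. By Corollary \ref{cor:escape} the exponent $n_g:O_g\to\Z$ is well defined. It is locally constant, and both $O_g$ and $n_g$ are $f$-invariant. Hence $n_{gg'}=n_g+n_{g'}$ on $O_g\cap O_{g'}$. Moreover, $n_f=1$, and $g$ is determined by the values of $n_g$ on a dense set. This gives the assertions on commutativity, torsion, and roots.

If $g$ lies on a one-parameter subgroup of the centralizer, then on a residual set $n_g$ is divisible by every positive integer, so $g$ is the identity. If $f$ has a dense orbit, then $n_g$ is constant.
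\end{proof}

By Lemma \ref{lem:approx}, for the full group the union of the sets $\mathcal R_\rho$ is dense in $\Diff^{\{M\}}(A)$. Thus Corollary \ref{cor:abelian} sharpens the non-surjectivity in \cite[Theorem 9.8]{KMR}: the image of the exponential mapping is meager in every step $\mathcal G_\rho$.

\section{Density of trivial centralizers}\label{sec:dense}

In the Beurling case the perturbations must be small for all $\rho$. As $\rho\to0$ the required factor $R(\rho,\kappa)$ grows, and with it the bound $L$ on the exponent in Theorem \ref{thm:generic}(1). We control the exponents by fixing the next value of $L$ one step in advance.

\begin{theorem}\label{thm:dense}
Let $M$ be quasianalytic. Then the set of $f\in\Diff^{[M]}(A)$ whose centralizer in $\Diff^{\{M\}}(A)$ is $\langle f\rangle$ is dense in $\Diff^{[M]}(A)$. Every real analytic volume preserving (resp.\ symplectic) diffeomorphism is a $C^{(M)}$-limit of volume preserving (resp.\ symplectic) diffeomorphisms in this set.
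\end{theorem}

\begin{proof}
By Lemma \ref{lem:approx} it suffices to show the following. Given $f_0\in G^\omega$, $\rho>0$, and a small $\varepsilon>0$, there is $f\in G$ of class $C^{(M)}$ with $\|f-f_0\|_\rho<\varepsilon$ and with trivial centralizer in $\Diff^{\{M\}}(A)$.

Put $\rho_j=\rho/j$, $R_j=R(\rho_j,j)$, and $Z_j=Z_j^{1,1}$, and drop the superscript $l=1$. We measure the distance of the $j$-jets of two mappings $u,u'$ at $p$ by $\max_{s\le j}\|D^s((u-u')\circ\pi)(p)\|$. By Corollary \ref{cor:escape}, after a small change of $f_0$ in $G^\omega$, there are $p_1$ and $L_1$ with $p_1\in O_{R_1,L_1}(f_0)$. Let $\mathcal N_0$ be the set of $(f,p)\in G\times A$ with $p\in O_{R_1,L_1}(f)$. Here $G$ has the $C^\infty$-topology.

Suppose that $j\ge1$ and that we have $f_{j-1}\in G^\omega$, $p_j$, $L_j$, and an open neighborhood $\mathcal N_{j-1}$ of $(f_{j-1},p_j)$ on which $p\in O_{R_j,L_j}(f)$. Choose $f'\in\mathcal R_{\rho_j}$ close to $f_{j-1}$. By Corollary \ref{cor:escape} there are $L_{j+1}\ge L_j$ and a non-periodic point $p_{j+1}\in O_{R_{j+1},L_{j+1}}(f')$ with
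\[
|p_{j+1}-p_j|<2^{-j}\qquad\text{and}\qquad(f',p_{j+1})\in\mathcal N_{j-1}.
\]
By Theorem \ref{thm:generic}(1), each $g\in Z_j(f')$ coincides near $p_{j+1}$ with a single power $f'^i$, $|i|\le L_j$. Indeed, $O_{R_j,L_j}(f')$ is open, and the points $f'^i(p_{j+1})$ are distinct.

Choose $0<\delta_j\le1/j$, smaller than all previous $\delta$'s and smaller than a third of the distance between any two of the points $f'^i(p_{j+1})$, $|i|\le L_{j+1}$. Since $K_j$ is compact, there is an open neighborhood $\mathcal N_j$ of $(f',p_{j+1})$, with closure in $\mathcal N_{j-1}$, such that every $(f,p)\in\mathcal N_j$ satisfies:
\begin{itemize}
\item[(a)] $p\in O_{R_{j+1},L_{j+1}}(f)$;
\item[(b)] the points $f^i(p)$, $|i|\le L_{j+1}$, have mutual distances greater than $2\delta_j$;
\item[(c)] for each $g\in Z_j(f)$ there is $|i|\le L_j$ such that the $j$-jets of $g$ and $f^i$ at $p$ are $\delta_j$-close.
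\end{itemize}
Finally choose $f_j\in G^\omega$ so close to $f'$ that $(f_j,p_{j+1})\in\mathcal N_j$ and $\|f_j-f_{j-1}\|_{\rho_j}<2^{-j-1}\varepsilon$.

The sequence $f_j$ converges in every norm $\|\ \|_{\rho_j}$. Its limit $f$ is of class $C^{(M)}$ and is $\varepsilon$-close to $f_0$; so it is a diffeomorphism and belongs to $G$. With $p=\lim p_j$, the pair $(f,p)$ lies in every $\mathcal N_j$.

Let $g\in\Diff^{\{M\}}(A)$ commute with $f$. Then $g\in Z_j(f)$ for all large $j$. Let $i_j$ be the exponent given by (c). The distance between $f^{i_j}(p)$ and $f^{i_{j+1}}(p)$ is at most $\delta_j+\delta_{j+1}\le2\delta_j$, and both exponents are bounded by $L_{j+1}$. By (b), $i_j=i_{j+1}$. So $i_j$ is eventually equal to a constant $i$, and by (c) the mappings $g$ and $f^i$ have the same Taylor series at $p$. Since $M$ is quasianalytic and $A$ is connected, $g=f^i$.
\end{proof}

\end{document}
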